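\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\HH}{\mathcal H}
\newcommand{\HS}{\mathcal S_2}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Frames arising from irreducible actions of type I groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a second countable locally compact group of type I, and let $\pi$ be any infinite-dimensional irreducible unitary representation of $G$. We prove that there is a vector $f$ such that, for every $\epsilon>0$, some discrete set $\Gamma\subset G$ makes $\pi(\Gamma)f$ a frame whose bounds have ratio at most $1+\epsilon$. No Lie structure, integrability or decay of matrix coefficients is assumed. For solvable groups that need not be of type I, a generic vector has this property unless some finite-rank projection has an equicontinuous orbit. We also show that orbit frames do not always exist: the discrete Heisenberg group has irreducible representations in which no finite union of orbits contains a frame. A finitely generated group of polynomial growth has orbit frames in all of its irreducible representations if and only if it is of type I.
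\end{abstract}

\section{Introduction and preliminaries}

Throughout, $G$ is a second countable locally compact group and $\pi$ is a continuous irreducible unitary representation of $G$ on a Hilbert space $\HH$. Given $f\in\HH$ and a countable set $\Gamma\subset G$, the family $\pi(\Gamma)f$ is an \textbf{orbit frame} if there are bounds $0<A\le B<\infty$ with
\[
A\|h\|^2\le\sum_{\gamma\in\Gamma}|\ip{h}{\pi(\gamma)f}|^2\le B\|h\|^2\qquad(h\in\HH).
\]
We say that $f$ \textbf{generates nearly tight frames} if, for every $\epsilon>0$, this holds with $B/A\le1+\epsilon$ for some closed discrete set $\Gamma$. The paper \cite{O1} of Oussa opens by asking which pairs $(G,\pi)$ admit an orbit frame.

Coorbit theory \cite{FG} gives a positive answer for integrable representations. Square-integrable ones are covered by the sampling theorem of Freeman and Speegle \cite{FS}, which rests on \cite{MSS} and was made nearly tight by Bownik \cite{Bo}. Without integrability, Oussa constructed explicit frames for representations induced from characters of normal subgroups \cite{O1,O2}. Orthonormal bases for many representations of nilpotent Lie groups were found in \cite{GR,O3}. The closest earlier work is \cite{O4}. There Oussa stores a Parseval frame inside one vector and retrieves it with the help of the decay of matrix coefficients. This gives near-Parseval orbit frames for exponential solvable Lie groups, for connected semisimple Lie groups with finite center, and for $\mathrm{SL}_d$ over local fields. In each case the decay and expansion that are needed come from the structure theory of the groups.

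The purpose of this paper is to answer the question for all groups of type I, and to show that the answer is negative for locally compact groups in general. Type I groups have not been classified, and their matrix coefficients need not decay. We replace decay by a trace on $C^*(G)$, obtained by averaging over conjugation. Both the vanishing and the non-vanishing of this trace lead to frames. Unlike those of \cite{O1}, our frames are not explicit, and we do not claim that they are exactly tight.

\subsection{Notation}

\begin{itemize}
\item Haar measures are left invariant, and $\lambda$ is the left regular representation. A \emph{density} is a nonnegative function in $C_c(G)$ with integral $1$.
\item For $f\in\HH$ we put $P_f=\ip{\cdot}{f}f$.
\item $\HS$ is the space of Hilbert--Schmidt operators on $\HH$, with norm $\|\cdot\|_2$. It carries the unitary representation $\sigma(g)T=\pi(g)T\pi(g)^*$. For a finite measure $\nu$ we write $\sigma(\nu)=\int\sigma(g)\,d\nu(g)$.
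\item A property holds for \emph{generic} $f$ if it holds on a dense $G_\delta$ subset of $\HH$.
\end{itemize}

\subsection{Type I groups and boundaries}

The group $G$ is of \textbf{type I} if each of its unitary representations generates a von Neumann algebra of type I. We use the following known results.

\begin{enumerate}
\item[(F1)] The type I property passes to quotients and to open subgroups. If $G$ is of type I, the image of $C^*(G)$ in any irreducible representation contains the compact operators (Glimm). A discrete group is of type I if and only if it is virtually abelian (Thoma), and then its irreducible representations are finite-dimensional. See \cite{BH,Di}.

\item[(F2)] A type I Lie group with a base of conjugation-invariant identity neighborhoods has an open subgroup of finite index whose commutator subgroup has compact closure. Indeed, its irreducible representations are finite-dimensional \cite{Ka,Pa}, so a subgroup of finite index is compact modulo its center \cite{Mo}, and \cite{GM} applies.

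\item[(F3)] Let $\omega$ be a multiplier on a second countable locally compact abelian group $D$, all of whose $\omega$-representations are of type I. Let $V$ be an irreducible $\omega$-representation. Then $V$ is scalar on a closed subgroup $R$ such that $\int_{D/R}P_{V(x)f}\,dx$ is a positive multiple of $I$ for each $f\ne0$. Indeed, by \cite[Theorems 3.1 and 3.3]{BK}, $V$ is, up to scalars, the only irreducible representation for a multiplier of $D/R$. It is therefore contained in the twisted regular representation.

\item[(F4)] The \textbf{Furstenberg boundary} $\partial G$ is a minimal compact $G$-space which is strongly proximal: the orbit closure of every probability measure contains a point mass. It admits a continuous equivariant map into every nonempty compact convex $G$-space \cite{Gl}.

\item[(F5)] The quotient of $G$ by its amenable radical has an open subgroup of finite index of the form $S\times D$. Here $S$ is a connected semisimple Lie group with trivial center and $D$ is totally disconnected \cite[Theorem 3.3.3]{BM}.

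\item[(F6)] For every $\epsilon>0$, a bounded continuous Parseval frame can be sampled, with repetitions allowed, to give a frame with $B/A\le1+\epsilon$ \cite[Section 7]{Bo}.
\end{enumerate}

\subsection{Wavelet theory and its totally disconnected analogues}

The following groups are of type I; see \cite{BH} for the first three items.

\begin{itemize}
\item (\textbf{Lie groups}) All exponential solvable groups, among them the affine, shearlet and Heisenberg groups, and all connected semisimple groups.
\item (\textbf{Algebraic groups}) All linear algebraic groups over local fields of characteristic zero, all reductive groups over local fields, and the adelic points of connected reductive groups over number fields.
\item (\textbf{Trees}) The automorphism group of a regular locally finite tree.
\item (\textbf{Cantor groups}) Semidirect products of abelian groups by compact groups, such as $(\bigoplus_{\mathbb N}\ZZ/3)\rtimes\prod_{\mathbb N}\{\pm1\}$. This solvable group acts irreducibly on $L^2$ of the Cantor set $\{1,2\}^{\mathbb N}\subset(\ZZ/3)^{\mathbb N}$. The coefficient of the constant function equals $-1/2$ at every standard generator of $\bigoplus\ZZ/3$, so it does not vanish at infinity.
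\end{itemize}

\subsection{Overview of the main results}

\subsubsection{A general procedure for constructing frames}

\begin{definition}
A vector $f$ is \textbf{resolving} if for every $\epsilon>0$ there are sequences $g_j\in G$ and $c_j\ge0$ such that
\[
(1-\epsilon)I\le\sum_jc_jP_{\pi(g_j)f}\le(1+\epsilon)I .
\]
The same definition applies to projective representations.
\end{definition}

The construction has five steps.

\begin{enumerate}
\item If $G$ is not discrete, resolving vectors generate nearly tight frames (Lemma \ref{sample}).
\item For $g\in G$ consider the map
\begin{equation}\label{Eg}
E_g(a)=\sigma(g)^*\sigma(a)\sigma(g)\qquad(a\in C^*(G)).
\end{equation}
Some limit $E$ of convex combinations of these maps is tracial and takes values in the commutant of $\sigma$ (Proposition \ref{average}). The action on $\partial G$ makes this possible even when $G$ is not amenable.
\item If $E=0$, a generic vector is resolving (Proposition \ref{dichotomy}).
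\item If $E\ne0$, we obtain a trace, and with it a bi-invariant pseudometric on $G$. Either a generic vector is again resolving, or some nonzero positive operator in $\HS$ has an orbit map that is continuous for this pseudometric (Proposition \ref{dichotomy}).
\item For groups of type I, the last case reduces to projective representations of abelian groups (Lemma \ref{traces} and Proposition \ref{mackey}).
\end{enumerate}

\begin{theorem}\label{main}
Let $G$ be of type I and let $\pi$ be an infinite-dimensional irreducible representation of $G$. Then some vector of $\HH$ generates nearly tight frames. A generic vector does so, except possibly when $\pi|_N$ is a direct sum of finite-dimensional representations for some closed normal subgroup $N$ with $G/N$ virtually abelian.
\end{theorem}

The first four steps also apply to many groups that are not of type I, including all solvable groups.

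\begin{theorem}\label{second}
Suppose that $G$ has a closed cocompact amenable subgroup, and let $\pi$ be irreducible. Then a generic vector generates nearly tight frames, or there is a nonzero projection $p$ of finite rank on $\HH$ such that
\begin{equation}\label{equi}
\lim_{x\to e}\ \sup_{g\in G}\|\sigma(g^{-1}xg)p-p\|=0 .
\end{equation}
\end{theorem}

\subsubsection{Representations without frames}

The type I hypothesis cannot be removed from Theorem \ref{main}, and the second alternative cannot be removed from Theorem \ref{second}.

\begin{theorem}\label{negative}
For a finitely generated discrete group $G$ of polynomial growth, the following are equivalent.
\begin{enumerate}
\item $G$ is of type I.
\item Every irreducible representation of $G$ has an orbit frame.
\item Every irreducible representation $\pi$ of $G$ has a frame which is a finite union of families $\pi(\Gamma_i)f_i$.
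\end{enumerate}
In particular, the discrete Heisenberg group has an irreducible representation with no orbit frame.
\end{theorem}

Absence of frames for one fixed window is known from the study of Fourier frames on spheres \cite{ILLW} and on Cantor sets \cite{DLT}. As in those papers, we play the upper frame bound against the lower one. The additional difficulty is that every window must be excluded.

\section{A toy example}

Let $G=\mathbb R\rtimes\mathbb R$ be the affine group, acting on $L^2(\mathbb R)$ by
\[
[\pi(x,s)f](t)=e^{2\pi ixe^{-t}}f(t-s).
\]
Let $\beta_\delta$ be the uniform probability measure on $\{(x,0):|x|\le\delta\}$. The operator $\sigma(\beta_\delta)$ multiplies an integral kernel by $\sin(u)/u$, where $u=2\pi\delta(e^{-t}-e^{-t'})$. It therefore tends strongly to the identity as $\delta\to0$, and to zero as $\delta\to\infty$. For $g=(0,s)$ we have
\begin{equation}\label{toy}
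\sigma(g)^*\sigma(\beta_\delta)\sigma(g)=\sigma(\beta_{\delta e^{-s}}).
\end{equation}

Fix a window $f$, a target $h$ and $\epsilon>0$. Choose $\delta$ so small that $\sigma(\beta_\delta)P_h$ is close to $P_h$. Then choose $s$ so negative that $\sigma(\beta_\delta)\sigma(g)P_f$ has norm much smaller than $\epsilon^2$. For the nearby window $f'=f+\epsilon\pi(g)^{-1}h$, the operator
\[
\epsilon^{-2}\int P_{\pi(xg)f'}\,d\beta_\delta(x)
\]
is close to $P_h$. This is the storage idea of \cite{O4}. Baire's theorem gives one window that works for every vector $h$ of an orthonormal basis, and that window is resolving.

We used that conjugates of a \emph{short} average tend to zero as $s\to-\infty$. Formula \eqref{toy} can also be read in the other direction. A \emph{long} average nearly annihilates $P_f$, while its conjugates tend to the identity as $s\to+\infty$. In a general group the first phenomenon may fail, and the second may recover only part of $P_h$. We shall see that a partial recovery is enough if it commutes with $\sigma(G)$.

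\section{Intermediate results}

\subsection{Resolving vectors}

Let $\CC(f)$ be the operator norm closure of the convex cone generated by $\{P_{\pi(g)f}:g\in G\}$. It contains $\sigma(\nu)P_f$ for every finite positive measure $\nu$. Put
\[
\RR=\{T\in\HS: T\in\CC(f)\text{ for generic }f\}.
\]
A countable intersection of dense $G_\delta$ sets is a dense $G_\delta$ set, so $\RR$ is a closed convex cone in $\HS$.

\begin{lemma}\label{sample}
\emph{(a)} If $I=\sum_jT_j$ weakly, with $T_j\in\CC(f)$, then $f$ is resolving. In particular, if $I=\sum_jT_j$ with $T_j\in\RR$, then a generic vector is resolving.

\emph{(b)} If $G$ is not discrete, every resolving vector generates nearly tight frames.
\end{lemma}

\begin{proof}
For (a), approximate $T_j$ within $\epsilon2^{-j}$ by a finite positive combination of the operators $P_{\pi(g)f}$.

For (b), let $S=\sum c_jP_{\pi(g_j)f}$ be close to $I$. The vectors $S^{-1/2}\pi(g_j)f$ form a bounded continuous Parseval frame for the measure $\sum c_j\delta_j$. By (F6), there is a sequence $(\gamma_n)$ such that $(\pi(\gamma_n)f)$ is a frame with $B/A$ as close to $1$ as we wish. Nonempty open subsets of $G$ are infinite, so we can choose distinct $\gamma_n'$ with $\sum_n\|\pi(\gamma_n')f-\pi(\gamma_n)f\|^2<\delta^2$. This changes the analysis operator by at most $\delta$ in norm. Finally, $\{\gamma_n'\}$ has no accumulation point $g$, since the upper frame inequality would fail for $h=\pi(g)f$.
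\end{proof}

The next lemma is a Baire category form of the storage argument of \cite{O4}. We shall need that weak convergence suffices in it.

\begin{lemma}\label{storage}
Let $\nu_k$ be probability measures on $G$ such that $\liminf_k\|\sigma(\nu_k)P_f\|=0$ for all $f$ in a dense subset of $\HH$. Let $u_k$ be unit vectors, and suppose that $T_k=\sigma(\nu_k)P_{u_k}$ converges weakly in $\HS$ to $T$. Then $T\in\RR$.
\end{lemma}

\begin{proof}
Let $O_n$ be the set of $f$ such that, for some $k\ge n$, the operator norm distance from $T_k$ to $\CC(f)$ is less than $1/n$. This set is open. Take $f$ in the given dense set and $\epsilon>0$, and put $s_k=\|\sigma(\nu_k)P_f\|$. Since $\ip{(\sigma(\nu)P_f)h}{h}=\int|\ip{h}{\pi(g)f}|^2d\nu(g)$, the Cauchy--Schwarz inequality gives
\[
\|\epsilon^{-2}\sigma(\nu_k)P_{f+\epsilon u_k}-T_k\|\le\epsilon^{-2}s_k+2\epsilon^{-1}s_k^{1/2}.
\]
Thus $f+\epsilon u_k\in O_n$ for a suitable $k$, and $O_n$ is dense.

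If $f\in\bigcap O_n$, then a bounded sequence in $\CC(f)$ converges to $T$ in the weak operator topology. It therefore converges weakly in the Banach space of compact operators. As $\CC(f)$ is closed and convex, it contains $T$.
\end{proof}

We now recall the Clifford--Mackey decomposition \cite{Ma}. Let $N$ be a closed normal subgroup, and suppose that $\pi|_N$ contains an irreducible representation $\kappa$. Then $\HH$ is the orthogonal sum of the translates of the $\kappa$-isotypic subspace $\HH_\kappa\otimes\HH'$. The stabilizer $L$ of this subspace is closed and has countable index, so it is open. Each $l\in L$ acts on the subspace as $U_l\otimes V_l$, and $V$ is an irreducible projective representation of $L/N$.

\begin{lemma}\label{clifford}
If $f_1$ is resolving for $\kappa$ and $f_2$ is resolving for $V$, then $f=f_1\otimes f_2$ is resolving for $\pi$.
\end{lemma}

\begin{proof}
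Let $S=\sum_ic_iP_{\kappa(n_i)f_1}$ and $\sum_jd_jP_{V_{l_j}f_2}$ both lie between $(1-\epsilon)I$ and $(1+\epsilon)I$, with $\epsilon<1$. Then
\[
\sum_{i,j}c_id_jP_{\pi(l_jn_i)f}=\sum_jd_j\,U_{l_j}SU_{l_j}^*\otimes P_{V_{l_j}f_2}
\]
lies between $(1-\epsilon)^2$ and $(1+\epsilon)^2$ times the projection onto $\HH_\kappa\otimes\HH'$. Now sum its conjugates over a set of representatives of $G/L$.
\end{proof}

\begin{proposition}\label{mackey}
Let $G$ be of type I. Let $N\subset G_1$ be closed normal subgroups of $G$ such that $G/G_1$ is finite and $G_1/N$ is abelian. If $\pi|_N$ is a direct sum of finite-dimensional representations, then $\pi$ has a resolving vector.
\end{proposition}

\begin{proof}
Suppose first that $G=G_1$. Let $\kappa\subset\pi|_N$ be irreducible and finite-dimensional, and let $f_1\neq0$ be a vector in its space. The Haar average of the conjugates of $P_{f_1}$ over the compact closure of $\kappa(N)$ is a positive scalar. Hence $f_1$ is resolving for $\kappa$.

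Let $\omega$ be the multiplier of $V$. By \cite[Theorems 8.2 and 8.3]{Ma}, the $\omega$-representations of $L/N$ correspond to the representations of $L$ that are multiples of $\kappa$ on $N$, and the correspondence preserves commutants. The open subgroup $L$ is of type I, so (F3) applies to $V$. Split the integral in (F3) over countably many sets of finite measure. The proof of Lemma \ref{sample}(a) then shows that $V$ has a resolving vector, and Lemma \ref{clifford} concludes this case.

In general, $\pi|_{G_1}$ is a finite sum of irreducible representations. Each has a resolving vector by the first case. Apply Lemma \ref{clifford} to the normal subgroup $G_1$. Now $V$ is an irreducible projective representation of a finite group, and each of its nonzero vectors is resolving by Schur's lemma.
\end{proof}

\subsection{The action on the boundary}

We need to know that a type I group acts transitively on $\partial G$. This is, in substance, the statement conjectured by Caprace, Kalantar and Monod \cite{CKM}, that type I groups have cocompact amenable subgroups. We know of no published proof, so we include one. It uses the classical ground state transform.

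\begin{lemma}\label{tdlc}
Let $G$ be totally disconnected and of type I, and let $\Xi$ be a nonempty compact $G$-space. Then some closed cocompact subgroup of $G$ preserves a probability measure on $\Xi$.
\end{lemma}

\begin{proof}
Fix a compact open subgroup $K$ and give it Haar measure $1$. Let $b\in L^1(G)$ be strictly positive and $K$-bi-invariant. Put $a=b^**b$ and $r=\|\lambda(a)\|>0$. The measure $a(g)\,dg$ is invariant under inversion.

\emph{Step 1: If a representation $\rho'$ has a vector $w\ne0$ with $\ip{\rho'(g)w}{w}\ge0$ for all $g$, then $\|\rho'(a)\|\ge r$.} This is well known, and the proof is short. The coefficient of $w'=\rho'(a)w$ is continuous and strictly positive. So for $0\le\psi\in C_c(G)$ there is $C$ with $\ip{\lambda(g)\psi}{\psi}\le C\ip{\rho'(g)w'}{w'}$ for all $g$. Integrating against $a^{*n}$ gives $\ip{\lambda(a)^n\psi}{\psi}\le C\|w'\|^2\|\rho'(a)\|^n$ for all $n$. Such functions $\psi$ are total in $L^2(G)$, and the spectral theorem gives the claim.

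\emph{Step 2: A ground state.} Consider the closed ideals $\mathcal I$ of $C_r^*(G)$ with $\|a+\mathcal I\|=r$. The closure of the union of a chain of such ideals is again one, so there is a maximal one, $\mathcal I$. Choose an irreducible representation $\rho$ that vanishes on $\mathcal I$ and has $\|\rho(a)\|=r$. Let $\mathcal J$ be the preimage under $\rho$ of the compact operators. By (F1) it is strictly larger than $\mathcal I$, so
\begin{equation}\label{gap}
\|a+\mathcal J\|<r .
\end{equation}
Hence $\rho(a)v=rv$ for some unit vector $v$, which is fixed by $K$. Put $\varphi(g)=\ip{\rho(g)v}{v}$.

There are unit vectors $\psi_i\in L^2(G)$ whose coefficients tend to $\varphi$ locally uniformly \cite[Proposition F.1.4]{BHV}. Averaging over $K$ and normalizing, we may take them to be fixed by $\lambda(K)$. Now
\[
r=\int a\varphi\le\int a|\varphi|\le\limsup_i\ip{\lambda(a)|\psi_i|}{|\psi_i|}\le r .
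\]
Thus $\varphi\ge0$, and so $\varphi(g^{-1})=\varphi(g)$. The eigenvalue equation gives
\[
r\varphi(y)=\int a(s)\varphi(y^{-1}s)\,ds\ge a(g)\varphi(y^{-1}g)\qquad(g,y\in G).
\]
Taking $g=y$ shows that $\varphi>0$. The functions $h_y(g)=\varphi(y^{-1}g)/\varphi(y)$ satisfy
\begin{equation}\label{harnack}
\int a(g)h_y(g)\,dg=r,\qquad h_{gy}(g)h_y(g^{-1})=1,\qquad \frac{a(g^{-1})}{r}\le h_y(g)\le\frac r{a(g)} .
\end{equation}
Let $Y$ be their closure under pointwise convergence on the countable set $G/K$. It is a compact metrizable $G$-space for the action $(xh)(g)=h(x^{-1}g)/h(x^{-1})$, and $xh_y=h_{xy}$.

\emph{Step 3: A quasi-invariant measure.} Expanding the square and using \eqref{harnack}, we get
\[
\int a(g)\int\frac{|\psi_i(g^{-1}y)-h_y(g)\psi_i(y)|^2}{h_y(g)}\,dy\,dg=2r-2\ip{\lambda(a)\psi_i}{\psi_i}\longrightarrow0 .
\]
The inner integral depends only on $gK$. Hence $\int|\psi_i(g^{-1}y)-h_y(g)\psi_i(y)|^2dy\to0$ for every $g$.

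Fix $z_0\in\Xi$, and push $|\psi_i(y)|^2dy$ forward by the equivariant map $y\mapsto(h_y,yz_0)$. Let $\widetilde m$ be a cluster point of these probability measures on $Y\times\Xi$, and let $m$ be its marginal on $Y$. The preceding limit gives
\begin{equation}\label{RN}
d(g_*\widetilde m)(h,z)=h(g)^2\,d\widetilde m(h,z),\qquad\int h(g)\,dm(h)=\varphi(g).
\end{equation}
So $G$ acts unitarily on $L^2(Y,m)$ by $(gF)(h)=h(g)F(g^{-1}h)$, and the coefficient of the constant $1$ is $\varphi$. We obtain an isometry $U:\HH_\rho\to L^2(Y,m)$ with $(U\rho(g)v)(h)=h(g)$. Since $h=1$ on $K$, the measure $m$ is $K$-invariant.

\emph{Step 4: A uniform bound.} Let $L\subset K$ be an open subgroup, $dl$ its normalized Haar measure, and $p_L=\int_L\rho(l)\,dl$. The vectors $w_y=p_L\rho(y)v/\varphi(y)$ satisfy
\[
0\le\ip{\rho(g)v}{w_y}=\int_Lh_y(lg)\,dl\le r/a(g).
\]
We claim that $C_L=\sup_y\|w_y\|$ is finite. Otherwise a sequence of unit vectors $w_{y_j}/\|w_{y_j}\|$ tends weakly to zero. Their coefficients are nonnegative and $L$-bi-invariant. A subsequence converges pointwise to a continuous, nonnegative, positive definite function with value $1$ at $e$. The corresponding state vanishes on $\mathcal J$, and hence so does its representation $\rho'$. By \eqref{gap}, $\|\rho'(a)\|<r$. This contradicts Step 1.

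Let $\mathcal P$ be the closed convex cone generated by $\rho(G)v$. Taking weak limits, we obtain a weakly continuous map $h\mapsto w_h$ from $Y$ to $\mathcal P$, with $\|w_h\|\le C_L$ and $\ip{\rho(g)v}{w_h}=\int_Lh(lg)\,dl$. Let $F\in L^2(Y,m)$ be nonnegative and $L$-invariant. Pairing with $\rho(g)v$ and using the $L$-invariance of $m$, we find
\begin{equation}\label{adjoint}
U^*F=\int F(h)w_h\,dm(h)\in\mathcal P,\qquad\|U^*F\|\le C_L\int F\,dm .
\end{equation}

\emph{Step 5: A compact orbit.} As $L$ varies, these functions $F$ are dense in the positive cone of $L^2(Y,m)$. Since $U\mathcal P$ consists of nonnegative functions, the projection $UU^*$ preserves positivity. If $F$ is real and $UU^*F=F$, then $UU^*|F|\ge|F|$, and comparing norms gives equality. The real continuous functions in the range of $U$ thus form a vector lattice. It contains the constants and separates the points of $Y$. By the Stone--Weierstrass theorem, $U$ is onto.

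For a $K$-invariant Borel set $B\subset Y$, \eqref{adjoint} now gives $m(B)^{1/2}\le C_Km(B)$. So $m(B)=0$ or $m(B)\ge C_K^{-2}$, and the support of $m$ is a finite union of $K$-orbits. The support is $G$-invariant. It therefore contains a compact $G$-orbit $O\cong G/M$ of positive measure.

Let $\Phi:C(\Xi)\to L^\infty(O,m)$ be the conditional expectation for $\widetilde m$, given the first coordinate. It is positive and unital. It is also equivariant, because the derivative in \eqref{RN} depends only on $h$. Each $\Phi(F)$ is consequently the uniform limit of its averages over small compact open subgroups, so it has a unique continuous representative. Evaluating at the base point of $O$ gives an $M$-invariant probability measure on $\Xi$.
\end{proof}

\begin{proposition}\label{transitive}
If $G$ is of type I, or has a closed cocompact amenable subgroup, then $G$ acts transitively on $\partial G$.
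\end{proposition}

\begin{proof}
It suffices to find a closed cocompact subgroup that fixes a probability measure on $\partial G$. The orbit of that measure is compact, so it contains a point mass. Then $\partial G$ has a compact orbit, and minimality finishes the proof. This settles the second case.

Let $G$ be of type I, and let $S\times D$ be as in (F5). The group $D$ is of type I by (F1). Let $M_S$ be a minimal parabolic subgroup of $S$. Its preimage in $G$ is amenable, so the probability measures on $\partial G$ that this preimage fixes form a nonempty compact convex $D$-space $\Xi$. By Lemma \ref{tdlc}, a closed cocompact subgroup $M_D\subset D$ preserves a probability measure on $\Xi$, and hence fixes its barycenter. The preimage of $M_S\times M_D$ is the required subgroup.
\end{proof}

\subsection{Averaging over conjugation}

We give the linear contractions $C^*(G)\to B(\HS)$ the topology of pointwise weak operator convergence. They form a compact metrizable convex set. Let $\EE$ be the closed convex hull of the maps $E_g$ in \eqref{Eg}. Its elements are positive maps.

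\begin{proposition}\label{average}
Suppose that $G$ acts transitively on $\partial G$. Then there is $E\in\EE$ such that
\[
E(x^{-1}ax)=E(a)\quad\text{and}\quad\sigma(x)E(a)=E(a)\sigma(x)\qquad(x\in G,\ a\in C^*(G)).
\]
\end{proposition}

\begin{proof}
Write $\partial G=G/M$. By (F4), $M$ has a fixed point in every nonempty compact convex $G$-space. The group $G$ has two commuting continuous affine actions on $\EE$, namely
\[
(x\cdot E)(a)=E(x^{-1}ax),\qquad E^y(a)=\sigma(y)E(a)\sigma(y)^* .
\]
They satisfy $x\cdot E_g^y=E_{xgy^{-1}}$.

Let $m$ be the image on $G/M$ of a probability measure $b_0(g)\,dg$, where $b_0$ is continuous and strictly positive. Call a sequence $(g_i)$ \emph{contracting} if $g_i^{-1}m$ tends to a point mass. Such sequences exist by strong proximality. If $(g_i)$ is contracting, so is $(xg_iy^{-1})$, because $x^{-1}m\ll m$. Let $\EE_0$ be the closed convex hull of all limits of $E_{g_i}$ along contracting sequences. It is nonempty and invariant under both actions.

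\emph{The first action.} Let $E\in\EE_0$ be fixed by $M$ for this action, and let $u\in\HS$. Write the positive functional $\ip{E(\cdot)u}{u}$ as $\ip{\rho(\cdot)\zeta}{\zeta}$. Then
\[
\phi_x:=\ip{(x\cdot E)(\cdot)u}{u}=\ip{\rho(\cdot)\rho(x)\zeta}{\rho(x)\zeta}
\]
is norm continuous in $x$ and depends only on $xM$. Thus $\|\phi_x-\phi_{x'}\|$ is a continuous invariant pseudometric on $\partial G$. It vanishes, because any two points of $\partial G$ can be moved toward a common limit. Hence $E$ is fixed by $G$.

\emph{The second action.} The fixed points of the first action in $\EE_0$ form a nonempty compact convex set, invariant under the second action. Choose $E$ in this set with $E^y=E$ for $y\in M$. Fix $a=a^*\in C_c(G)$ and put $T_{yM}=E^y(a)$. This is a strongly continuous family of self-adjoint operators indexed by $\partial G$, and $\sigma(w)T_\xi=T_{w\xi}\sigma(w)$. We show that it is constant, by a variant of Mautner's argument.

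Since $G/M$ is compact, there is $C$ such that $|a|*\delta_\xi\le Cm$ for all $\xi\in\partial G$. Suppose that $E_{g_i}\to E'$ and $g_i^{-1}m\to\delta_{\xi_0}$. For $\xi\in\partial G$ and $u,v\in\HS$,
\begin{align*}
|\ip{(E_{g_i}(a)T_\xi-T_{\xi_0}E_{g_i}(a))u}{v}|
&\le\|u\|_2\int_G|a(s)|\,\|(T_{g_i^{-1}sg_i\xi}-T_{\xi_0})v\|_2\,ds\\
&\le C\|u\|_2\int_{\partial G}\|(T_{\xi'}-T_{\xi_0})v\|_2\,d(g_i^{-1}m)(\xi').
\end{align*}
The last integral tends to zero. So $E'(a)T_\xi=T_{\xi_0}E'(a)$ does not depend on $\xi$. Passing to the closed convex hull,
\[
E'(a)(T_\xi-T_{\xi'})=0\qquad(E'\in\EE_0,\ \xi,\xi'\in\partial G).
\]
Both $T_\xi$ and $T_{\xi'}$ are of the form $E'(a)$ with $E'\in\EE_0$. Hence $(T_\xi-T_{\xi'})^2=0$, and $T_\xi=T_{\xi'}$. Such functions $a$ span a dense subspace of $C^*(G)$, so the proof is complete.
\end{proof}

By a \emph{trace} we mean a continuous, conjugation-invariant, positive definite function on $G$. We identify it with a positive functional on $C^*(G)$. If the map $E$ above is not zero, then
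\begin{equation}\label{tau}
\tau(a)=\ip{E(a)u_0}{u_0}
\end{equation}
is a nonzero trace for some $u_0\in\HS$.

\begin{proposition}\label{dichotomy}
Let $E$ be as in Proposition \ref{average}.

\emph{(a)} If $E=0$, then a generic vector is resolving.

\emph{(b)} Let $\tau$ be given by \eqref{tau}, and let $\tau_0\ne0$ be a trace such that $\tau-\tau_0$ is positive definite. Put $\ell(x)=(2\tau_0(e)-2\operatorname{Re}\tau_0(x))^{1/2}$. Then a generic vector is resolving, or there is a nonzero positive $\eta\in\HS$ such that
\begin{equation}\label{cont}
\lim_{s\to0}\ \sup_{\ell(x)\le s}\|\sigma(x)\eta-\eta\|_2=0 .
\end{equation}
\end{proposition}

\begin{proof}
Fix an orthonormal basis $(h_j)$ of $\HH$.

(a) For every density $a$ and every $f$,
\[
\inf_g\|\sigma(a)\sigma(g)P_f\|_2^2=\inf_g\ip{E_g(a^**a)P_f}{P_f}\le\ip{E(a^**a)P_f}{P_f}=0 .
\]
Let $a_k$ be densities whose supports shrink to $e$. Let $(f_k)$ list each element of a countable dense subset of $\HH$ infinitely often. Choose $g_k$ with $\|\sigma(a_k)\sigma(g_k)P_{f_k}\|_2<1/k$. Apply Lemma \ref{storage} with $\nu_k=a_k*\delta_{g_k}$ and $u_k=\pi(g_k)^{-1}h_j$. Here $T_k=\sigma(a_k)P_{h_j}\to P_{h_j}$, so $P_{h_j}\in\RR$. Lemma \ref{sample}(a) concludes.

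(b) Write $\tau_0=\ip{\rho(\cdot)\zeta}{\zeta}$. Then $\ell(x)=\|\rho(x)\zeta-\zeta\|$ is continuous and subadditive. Put $\eta_0=\sum2^{-j}P_{h_j}$. For $t>0$, let $D_t$ be the closure in $\HS$ of the convex set
\[
\{\sigma(b)\eta_0: b\text{ is a density with support in }\{\ell<t\}\}.
\]
The distance $d(t)$ from $0$ to $D_t$ is nonincreasing in $t$. Put $t_0=\|\zeta\|/2$.

\emph{Case 1: $d(t_0)>0$.} Choose a point $t<t_0$ at which $d$ is continuous, and let $\eta$ be the element of least norm in $D_t$. It is positive and nonzero. If $\ell(x)\le s$, then $\eta$ and $\sigma(x)\eta$ both lie in $D_{t+s}$, and so does their midpoint. The parallelogram law gives
\[
\|\sigma(x)\eta-\eta\|_2^2\le4\bigl(d(t)^2-d(t+s)^2\bigr),
\]
which proves \eqref{cont}.

\emph{Case 2: $d(t_0)=0$.} Choose densities $b_k$ with support in $\{\ell<t_0\}$ such that $\sigma(b_k)\eta_0\to0$. If $f$ is a finite combination of the $h_j$, then $P_f\le C\eta_0$ for some $C$, so $\|\sigma(b_k)P_f\|_2\to0$. By approximation this holds for every $f$. The densities $c_k=b_k^**b_k$ therefore satisfy
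\begin{equation}\label{ck}
\|\sigma(c_k)P_f\|_2\to0\quad(f\in\HH),\qquad\tau(c_k)\ge\|\rho(b_k)\zeta\|^2\ge t_0^2 .
\end{equation}
After passing to a subsequence, $E(c_k)$ has a weak operator limit $\Psi$. It commutes with $\sigma(G)$. It is nonzero, because $\ip{\Psi u_0}{u_0}\ge t_0^2$.

We claim that $\Psi P_h\in\RR$ for each unit vector $h$. If not, there is $S\in\HS$ with $\operatorname{Re}\ip{T}{S}\le0$ for all $T\in\RR$ and $\operatorname{Re}\ip{\Psi P_h}{S}>1$. Since $E\in\EE$, for all large $k$ there is $g_k$ such that
\[
T_k=E_{g_k}(c_k)P_h=\sigma(\delta_{g_k^{-1}}*c_k)P_{\pi(g_k)h}
\]
satisfies $\operatorname{Re}\ip{T_k}{S}>1$. By \eqref{ck} and Lemma \ref{storage}, the weak limit of a subsequence of $(T_k)$ belongs to $\RR$. This is a contradiction.

Both $\Psi$ and $\Psi^*$ lie in the weak operator closed convex hull of $\sigma(G)$. So they send each $P_f$ to a positive operator of trace at most $\|f\|^2$. Consequently
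\[
\sum_j\ip{(\Psi P_{h_j})f}{f}=\sum_j\ip{P_{h_j}}{\Psi^*P_f}=\operatorname{tr}(\Psi^*P_f)\le\|f\|^2 .
\]
This bounded quadratic form in $f$ is $\pi(G)$-invariant, because $\Psi^*$ commutes with $\sigma(G)$. It is nonzero, because $\Psi^*\neq0$ and the operators $P_f$ are total in $\HS$. By Schur's lemma, $\sum_j\Psi P_{h_j}=cI$ with $c>0$. Lemma \ref{sample}(a) shows that a generic vector is resolving.
\end{proof}

\begin{lemma}\label{traces}
Let $G$ be of type I and let $\tau\ne0$ be a trace. Then there are a trace $\tau_0\ne0$ and closed normal subgroups $N_0\subset N\subset G_1$ of $G$ such that:
\begin{enumerate}
\item $\tau-\tau_0$ is positive definite and $\tau_0$ is constant on $N_0$;
\item $N/N_0$ is compact, $G_1/N$ is abelian and $G/G_1$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
The traces of norm at most $1$ form a compact metrizable convex set. A nonzero extreme point generates a finite factor of type I. It is therefore the normalized character $\chi_\alpha$ of a finite-dimensional irreducible representation $\alpha$. Choquet's theorem gives $\tau=\int\chi_\alpha\,d\mu(\alpha)$ with $\mu\ne0$.

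For an open neighborhood $W$ of $e$, let
\[
\Omega_W=\{\alpha:\|\alpha(x)-I\|\le1/2\text{ for all }x\in W\}.
\]
This set is Borel: it suffices to test countably many $x$, and $\|\alpha(x)-I\|=\lim_k\chi_\alpha((2-x-x^{-1})^k)^{1/2k}$. Countably many of these sets cover all $\alpha$, so we may fix $W$ with $\mu(\Omega_W)>0$. Put
\[
\tau_0=\int_{\Omega_W}\chi_\alpha\,d\mu(\alpha),\qquad\rho=\bigoplus_{\alpha\in\Omega_W}\alpha,\qquad N_0=\ker\rho .
\]
Then (1) holds.

By the spectral theorem, a unitary $U$ with $\|U^j-I\|\le1/2$ for $1\le j\le k$ satisfies $\|U-I\|\le1/k$. Hence $\rho$ is norm continuous, and the image of $W$ in $Q=G/N_0$ contains no nontrivial subgroup. By the Gleason--Yamabe theorem, $Q$ is a Lie group. The function $X\mapsto\|d\rho(X)\|$ is an $\operatorname{Ad}$-invariant norm on its Lie algebra. The exponentials of small balls thus form a base of invariant identity neighborhoods.

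By (F2), $Q$ has an open subgroup $Q_1$ of finite index such that $\overline{[Q_1,Q_1]}$ is compact. Intersecting its conjugates, we may assume that $Q_1$ is normal. Let $G_1$ and $N$ be the preimages of $Q_1$ and $\overline{[Q_1,Q_1]}$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{main}}

Since $\pi$ is infinite-dimensional, (F1) shows that $G$ is not discrete. By Lemma \ref{sample}(b), it suffices to find resolving vectors. Propositions \ref{transitive} and \ref{average} provide the map $E$. If $E=0$, a generic vector is resolving by Proposition \ref{dichotomy}(a).

Otherwise, apply Lemma \ref{traces} to a nonzero trace of the form \eqref{tau}, and apply Proposition \ref{dichotomy}(b) to the resulting $\tau_0$. Either a generic vector is resolving, or we obtain $\eta$ satisfying \eqref{cont}.

In the latter case $\eta$ is fixed by $N_0$, because $\ell$ vanishes on $N_0$. Its average over the compact group $N/N_0$ is a nonzero positive compact operator that commutes with $\pi(N)$. The top eigenspace of this operator is a finite-dimensional subrepresentation of $\pi|_N$. Its translates span $\HH$, so $\pi|_N$ is a direct sum of finite-dimensional representations. This is the exceptional case of the theorem, and Proposition \ref{mackey} gives a resolving vector. \qed

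\subsection{Proof of Theorem \ref{second}}

If $G$ is discrete, \eqref{equi} holds for every $p$. Assume that $G$ is not discrete. Apply Propositions \ref{transitive}, \ref{average} and \ref{dichotomy}, with $\tau_0=\tau$ if $E\neq0$. If a generic vector is resolving, Lemma \ref{sample}(b) finishes the proof.

Otherwise we obtain $\eta$ satisfying \eqref{cont}. Since $\ell$ is continuous and conjugation invariant, \eqref{equi} holds with $\eta$ in place of $p$. The projection onto the top eigenspace of $\eta$ is $p=F(\eta)$ for a continuous function $F$, and $\sigma(w)p=F(\sigma(w)\eta)$ for all $w\in G$. The map $T\mapsto F(T)$ is norm continuous on bounded sets of self-adjoint operators. Hence \eqref{equi} holds for $p$. \qed

\subsection{Proof of Theorem \ref{negative}}

Let $\mathcal A$ be the $*$-algebra with basis $X^kZ^l$ ($k,l\in\ZZ$), where $X$ and $Z$ are unitary and $XZ=-ZX$. Let $S_1,S_2,S_3$ be the Pauli matrices. Define a $*$-homomorphism $q:\mathcal A\to M_2(\mathbb C)$ by $q(X)=S_1$ and $q(Z)=S_3$, so that $q(iXZ)=S_2$.

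For signs $\varepsilon,\delta\in\{\pm1\}$, let $v_{\varepsilon\delta}$ be a unit eigenvector of $\varepsilon S_1+\varepsilon\delta S_2+\delta S_3$ with eigenvalue $\sqrt3$. Put $v=v_{11}$ and $\psi(x)=\ip{q(x)v}{v}$. A direct computation gives
\begin{equation}\label{tetra}
\psi(X)=1/\sqrt3,\qquad|\ip{v_{\varepsilon\delta}}{v}|^2=1/3\quad\text{for }(\varepsilon,\delta)\ne(1,1).
\end{equation}
Given unitaries $X_n,Z_n$ and $x=\sum c_{kl}X^kZ^l\in\mathcal A$, we write $x_n=\sum c_{kl}X_n^kZ_n^l$.

\begin{lemma}\label{obstruction}
Let $\pi$ be an irreducible representation of a countable group $G$, whose operators commute up to scalars. Suppose that there are a unitary $J$ and operators $X_n,Z_n\in\pi(G)$ such that:
\begin{enumerate}
\item[(i)] $J\pi(g)J^{-1}$ is a scalar multiple of $\pi(g)^{-1}$ for every $g$;
\item[(ii)] $X_nZ_n+Z_nX_n$, $[X_n,\pi(g)]$ and $[Z_n,\pi(g)]$ tend to zero in norm for every $g$;
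\item[(iii)] $x_n\to\psi(x)I$ weakly for every $x\in\mathcal A$.
\end{enumerate}
Then no finite union of families $\pi(\Gamma_i)f_i$ is a frame, even if the $\Gamma_i$ may have repetitions.
\end{lemma}

\begin{proof}
By (ii), the maps $x\mapsto x_n$ preserve products and adjoints up to errors that tend to zero in norm. So (iii) gives
\begin{equation}\label{norms}
\|x_nu\|\to\|q(x)v\|\,\|u\|,\qquad\|x_n^*u\|\to\|q(x)^*v\|\,\|u\|\qquad(u\in\HH).
\end{equation}
Fix a unit vector $h$ and put $h_n=(X_n^*-3^{-1/2})h$. Then $\|h_n\|^2\to2/3$. It suffices to show that
\begin{equation}\label{goal}
\sum_{\gamma\in\Gamma}|\ip{\pi(\gamma)f}{h_n}|^2\to0
\end{equation}
whenever $f\ne0$ and $\pi(\Gamma)f$ has a finite upper frame bound $B$.

\emph{Step 1.} We show that if $q(x)v=0$, then
\begin{equation}\label{right}
\sum_{\gamma\in\Gamma}|\ip{\pi(\gamma)x_nf}{u}|^2\to0\qquad(u\in\HH).
\end{equation}
Since the operators commute up to scalars, each family $\pi(\Gamma)\pi(g)f$ has upper bound $B$. So the families $\pi(\Gamma)x_nf$ have the common upper bound $B(\sum|c_{kl}|)^2$. It is therefore enough to prove \eqref{right} on the total set of vectors $u=\pi(g)Jf$. For these, (i) gives
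\[
|\ip{\pi(\gamma)x_nf}{\pi(g)Jf}|=|\ip{J^{-1}\pi(g)^{-1}x_nf}{\pi(\gamma)f}| .
\]
The sum in \eqref{right} is then at most $B\|x_nf\|^2$, which tends to zero by \eqref{norms}.

\emph{Step 2.} Let $\mathcal L$ be the space of bounded sequences in $\ell^2(\Gamma)$ modulo null sequences. It is a module over $\ell^\infty(\mathbb N\times\Gamma)$. For $x\in\mathcal A$, let $\Lambda(x)\in\mathcal L$ be the class of
\[
(n,\gamma)\mapsto\ip{x_n\pi(\gamma)f}{h}.
\]
If $q(x)^*v=0$, then $x_n^*h\to0$, and so $\Lambda(x)=0$. Thus $\Lambda(x)$ depends linearly on the row vector $v^*q(x)$. That is, there is a column $w\in\mathcal L^2$ with
\[
\Lambda(x)=v^*q(x)w\qquad(x\in\mathcal A).
\]

Define unimodular functions $s,t$ on $\mathbb N\times\Gamma$ by $\pi(\gamma)X_n=sX_n\pi(\gamma)$ and $\pi(\gamma)Z_n=tZ_n\pi(\gamma)$. Let $\widetilde q:\mathcal A\to M_2(\ell^\infty(\mathbb N\times\Gamma))$ be the homomorphism with $\widetilde q(X)=sS_1$ and $\widetilde q(Z)=tS_3$. The class of $\ip{\pi(\gamma)x_nf}{h}$ is $v^*\widetilde q(x)w$. By Step 1 it vanishes when $q(x)v=0$. We may apply this to $yx$ for $y=1,X,Z,XZ$. The corresponding rows $v^*q(y)$ span $\mathbb C^2$, so
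\begin{equation}\label{relation}
q(x)v=0\quad\Longrightarrow\quad\widetilde q(x)w=0 .
\end{equation}

\emph{Step 3.} Apply \eqref{relation} to $X^2-1$, to $Z^2-1$ and to $X+iXZ+Z-\sqrt3$. We get
\[
(s^2-1)w=(t^2-1)w=0,\qquad(sS_1+stS_2+tS_3)w=\sqrt3\,w .
\]
Partition $\mathbb N\times\Gamma$ into four sets according to the signs $(\varepsilon,\delta)$ of $(\operatorname{Re}s,\operatorname{Re}t)$, counting $0$ as positive. Let $\chi$ be the indicator of one of these sets. On it, $|s+\varepsilon|$ and $|t+\delta|$ are at least $\sqrt2$. Hence $(s-\varepsilon)\chi w=(t-\delta)\chi w=0$. It follows that $\chi w=v_{\varepsilon\delta}\,c$ for some $c\in\mathcal L$, and that $\chi\Lambda(1)=\ip{v_{\varepsilon\delta}}{v}\,c$.

Suppose that $(\varepsilon,\delta)\ne(1,1)$. By (ii), for each fixed $\gamma$ we have $\chi(n,\gamma)=0$ for all large $n$. Since $\Lambda(1)$ is the class of a constant sequence, dominated convergence gives $\chi\Lambda(1)=0$. By \eqref{tetra}, $c=0$.

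Therefore $w=v\,c$ for some $c\in\mathcal L$, and $\Lambda(x)=\psi(x)c$ for all $x$. Taking $x=X-3^{-1/2}$ gives $\Lambda(x)=0$, which is \eqref{goal}.
\end{proof}

\begin{lemma}\label{existence}
For each $d\ge1$, the discrete Heisenberg group $H_{2d+1}(\ZZ)$ has a representation satisfying the hypotheses of Lemma \ref{obstruction}.
\end{lemma}

\begin{proof}
Fix an irrational number $\theta$. Let $A_\theta$ be the rotation algebra, generated by unitaries with $UV=e^{2\pi i\theta}VU$. It is simple, and it has an irreducible representation $\pi_0$ on $\ell^2(\ZZ)$ given by $U\delta_k=e^{2\pi ik\theta}\delta_k$ and $V\delta_k=\delta_{k+1}$. The automorphism $\beta$ that inverts $U$ and $V$ is implemented there by $J_0\delta_k=\delta_{-k}$. Let $\Sigma$ be the compact metrizable set of $\beta$-invariant states of $A_\theta$.

Choose integers $j_n\to\infty$ with $j_n\theta\to0$ modulo $1$. Choose integers $k_n\to\infty$ such that $k_n\theta$ is within $1/(nj_n)$ of $1/(2j_n)$ modulo $1$. Then $j_nk_n\theta\to1/2$ modulo $1$. So $X_n=U^{j_n}$ and $Z_n=V^{k_n}$ satisfy (ii) in every representation of $A_\theta$.

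\emph{The pure states of $A_\theta$ in $\Sigma$ form a dense $G_\delta$ subset of $\Sigma$.} Pure states form a $G_\delta$ set, so only density needs proof. By Glimm's lemma \cite[11.2.1]{Di}, a given $\phi\in\Sigma$ can be approximated on finitely many monomials by the vector state of a finitely supported unit vector $\xi\in\ell^2(\ZZ)$. Replace $\xi$ by $V^m\xi$, with $m$ large and $m\theta$ close to an integer. This keeps the approximation and moves the support far to the right. The vector state of $(\xi+J_0\xi)/\sqrt2$ is pure and $\beta$-invariant. On the given monomials the cross terms vanish, so this state approximates $(\phi+\phi\circ\beta)/2=\phi$.

\emph{For each $j$, the following open set is dense in $\Sigma$:}
\[
O_j=\bigcup_{n\ge j}\bigl\{\phi\in\Sigma:|\phi(X_n^kZ_n^l)-\psi(X^kZ^l)|<1/j\text{ for }|k|,|l|\le j\bigr\}.
\]
Let $A_{1/2}$ be the $C^*$-completion of $\mathcal A$. Along any subsequence, $a\otimes x\mapsto(ax_n)_n$ defines a $*$-homomorphism from $A_\theta\otimes A_{1/2}$ into $\ell^\infty(A_\theta)/c_0(A_\theta)$. Checking on monomials, we see that an ultrafilter limit of the canonical trace of $A_\theta$ pulls back to the canonical trace of the tensor product. The latter trace is faithful, so the homomorphism is injective. Hence, if $z$ is a self-adjoint element of the algebraic tensor product and $(z_n)$ is a self-adjoint representative of its image, then the top of the spectrum of $z_n$ tends to that of $z$.

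Let $\phi\in\Sigma$. For every such $z$ we obtain
\[
(\phi\otimes\psi)(z)\le\lim_n\ \max\{\phi'(z_n):\phi'\text{ a state of }A_\theta\}.
\]
Separation of convex sets in finite dimensions and a diagonal argument now give states $\phi_n\to\phi$ with $\phi_n(x_n)\to\psi(x)$ for all $x\in\mathcal A$. Since $\psi(X^{-k}Z^{-l})=\psi(X^kZ^l)$, the states $(\phi_n+\phi_n\circ\beta)/2$ have the same two properties. They lie in $O_j$ for large $n$, which proves density.

By Baire's theorem there is a pure state $\phi\in\bigcap_jO_j$. Along a subsequence, $\phi(x_n)\to\psi(x)$ for all $x\in\mathcal A$. Let $\pi_1$ be the irreducible representation defined by $\phi$. Since $\phi$ is $\beta$-invariant, a unitary $J_1$ implements $\beta$ in $\pi_1$, and this gives (i). By (ii) and irreducibility, every weak cluster point of $\pi_1(x_n)$ is scalar. Evaluating at the cyclic vector gives (iii).

Finally, let the $d$ pairs of standard generators of $H_{2d+1}(\ZZ)$ act as $U$ and $V$ in the successive factors of $\pi_1\otimes\pi_0^{\otimes(d-1)}$. This representation is irreducible. It satisfies (i)--(iii) with $J=J_1\otimes J_0^{\otimes(d-1)}$ and with $X_n,Z_n$ acting in the first factor.
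\end{proof}

We can now prove Theorem \ref{negative}. If $G$ is of type I, its irreducible representations are finite-dimensional, and every nonzero orbit contains a basis. Thus (1) implies (2), which implies (3).

Suppose that $G$ is not of type I. By Gromov's theorem and (F1), it has a nonabelian torsion-free nilpotent subgroup of finite index. Let $\mathfrak g$ be the rational Malcev Lie algebra of this subgroup. Divide $\mathfrak g$ by a hyperplane of $[\mathfrak g,\mathfrak g]$ containing $[\mathfrak g,[\mathfrak g,\mathfrak g]]$, and then by an abelian direct summand, to obtain a Heisenberg algebra. The image of the subgroup in $H_{2d+1}(\mathbb Q)$ is commensurable with $H_{2d+1}(\ZZ)$. It therefore contains a dilate of $H_{2d+1}(\ZZ)$ with finite index. So some subgroup $G_0$ of finite index in $G$ maps onto $H_{2d+1}(\ZZ)$.

Let $\rho$ be the representation of Lemma \ref{existence}, pulled back to $G_0$. Extend one of its vector states to a pure state of $C^*(G)$. This gives an irreducible representation $\pi$ of $G$ whose restriction to $G_0$ contains $\rho$. Let $\Pi$ be the projection onto the space of $\rho$.

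Suppose that a finite union of families $\pi(\Gamma_i)f_i$ is a frame. Write each $\gamma\in\Gamma_i$ as $\gamma_0t$, with $\gamma_0\in G_0$ and $t$ in a fixed finite set of coset representatives. Then
\[
\Pi\pi(\gamma)f_i=\rho(\gamma_0)\,\Pi\pi(t)f_i .
\]
These vectors form a frame for the space of $\rho$, and they make up finitely many orbit families. This contradicts Lemma \ref{obstruction}. Hence (3) implies (1). \qed

\end{document}
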